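\documentclass{amsart}

\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\title[The spectral gap above the bosonic Laughlin state]{The oscillator Racah algebra,\\ Krawtchouk polynomials,\\ and the spectral gap above the bosonic Laughlin state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The contact interaction of $N$ bosons in the lowest Landau level is a sum of spectral projectors of generators of the oscillator Racah algebra. Its square is estimated with the help of the $6j$-symbols of the oscillator algebra. We prove that every nonzero eigenvalue is at least $1/15$, for all particle numbers and all angular momenta. This settles the spectral gap conjecture for the Laughlin state at filling factor $1/2$ in the plane. We also prove that the energy grows at least linearly when the angular momentum is lowered below that of the Laughlin state.
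\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is devoted to the Hamiltonian $H_N=\sum_{i<j}P_{ij}$ of $N$ bosons in the lowest Landau level of the plane, where $P_{ij}$ projects onto relative angular momentum zero for the pair $\{i,j\}$. We shall show that
\[
\operatorname{spec}(H_N)\subset\{0\}\cup[1/15,\infty)\qquad\text{for every }N.
\]
From a local version of that result we shall deduce the inequality
\[
H_N\geq \frac{c}{N}\big(N(N-1)-L_N\big),
\]
in which $L_N$ is the total angular momentum and $c>0$ is a universal constant.

Laughlin's wave functions \cite{Laughlin} are the basis of the theory of the fractional quantum Hall effect. Haldane \cite{Haldane} and Trugman and Kivelson \cite{TK} found short-range interactions for which they are exact ground states. The first of these interactions is $H_N$, and it singles out the state $\prod_{i<j}(z_i-z_j)^2$ of filling factor $1/2$. It is also the effective Hamiltonian of a rapidly rotating Bose gas \cite{WGS,Cooper} and has been derived as such from the many-body Schr\"odinger operator \cite{LS,SY}. The theory requires the zero modes to be separated from the rest of the spectrum by a gap that stays open as $N\to\infty$. This statement is known as the spectral gap conjecture. It is well supported by numerical work \cite{RJ}. Lewin and Seiringer \cite{LS} raised it as a mathematical problem for $H_N$, and Rougerie \cite{Rougerie} formulated it for all Laughlin states. The unknown gap enters, for instance, the conditions under which strongly correlated phases are obtained in \cite{RSY}.

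Let us recall the rigorous results that come closest. The lowest eigenvalue of $H_N$ at angular momentum $L$, called the yrast line, is known for $L\leq N$ \cite{BP,HV}, whereas the Laughlin state has $L=N(N-1)$. Nachtergaele, Warzel and Young \cite{NWY} proved a uniform gap for a truncation of the fermionic interaction on a thin cylinder. Warzel and Young \cite{WY} did the same for a truncation of the bosonic interaction considered here. These models are one-dimensional chains with finitely many couplings per site. Lemm, Nachtergaele, Warzel and Young \cite{LNWY} compared the charge gap with the neutral gap, and Lieb, Rougerie and Yngvason \cite{LRY} bounded the density of the zero modes. To our knowledge, no lower bound independent of $N$ has been available for the gap of $H_N$ itself.

Our starting point is the work of Cramp\'e, van de Vijver and Vinet \cite{CVV} on the algebra generated by the intermediate Casimir operators of the oscillator algebra. They showed that this algebra contains $\mathfrak{sl}_{n-1}$, that a change of coupling tree is an orthogonal transformation, and that the recoupling coefficients are the matrix elements of this transformation in symmetric representations. For three factors one recovers the Krawtchouk polynomials of \cite{VdJ}. The lowest Landau level is a representation of the oscillator algebra and $P_{ij}$ projects onto the kernel of an intermediate Casimir operator. The three-body part of $H_N^2$ is therefore a $6j$-symbol. It has no definite sign, and this is the difficulty. We control it with the \emph{other} diagonal $6j$-symbols, each of which gives a linear inequality for the distribution of the bosons around a colliding pair. Four of these inequalities and a bound on the occupation of coherent states are enough. All the arithmetic can be checked by hand.

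Some further ingredients are borrowed. Proving $H^2\geq\gamma H$ is the usual route to a gap for a sum of projectors \cite{Knabe}. Our linear inequalities are positivity conditions for reduced density matrices in the sense of \cite{GP}; conditions of that kind were applied numerically to Landau levels in \cite{GLLWK}. The way in which we combine them is modelled on Delsarte's linear programming bound \cite{Delsarte}. In section \ref{yrast} we use localization in Fock space, as presented in \cite{Lewin}.

We proceed in the following order. Section \ref{definitions} expresses the Hamiltonian through the oscillator algebra. In section \ref{recoupling} we compute the recoupling coefficients for three bosons and apply them to $N$ bosons. The gap is established in section \ref{gap} and the bound on the yrast line in section \ref{yrast}. Some closing comments follow. Appendix \ref{calculation} contains the verification of one numerical inequality.

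\section{The oscillator algebra and the contact interaction}\label{definitions}

Let $\mathcal B$ be the space of entire functions that are square integrable for $\pi^{-1}e^{-|z|^2}d^2z$. The functions $z^m/\sqrt{m!}$ form an orthonormal basis. The oscillator algebra acts on $\mathcal B$ by $A_+=z$, $A_-=\partial$ and $A_0=z\partial$, with central element equal to $1$. The intermediate Casimir operators on $\mathcal B^{\otimes N}$ are
\[
Q_K=|K|\sum_{i\in K}z_i\partial_i-\sum_{i,j\in K}z_i\partial_j,\qquad \emptyset\neq K\subset\{1,\dots,N\}.
\]
They generate a representation of the oscillator Racah algebra \cite{CVV}. In particular $Q_{ij}/2=(z_i-z_j)(\partial_i-\partial_j)/2$ is the relative angular momentum of a pair. Orthogonal changes of the variables $z_1,\dots,z_N$ act unitarily on $\mathcal B^{\otimes N}$.

\begin{definition}
Let $P_{ij}$ be the orthogonal projector onto $\ker Q_{ij}$ and let $\mathcal H_N\subset\mathcal B^{\otimes N}$ be the subspace of symmetric functions. On $\mathcal H_N$ we set
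\[
H_N=\sum_{i<j}P_{ij},\qquad L_N=\sum_i z_i\partial_i .
\]
\end{definition}

These two operators commute. We write $H$ and $L$ when the number of particles is understood. For a one-body operator $V$ and a two-body operator $T$ we put $\widehat V=\sum_iV_i$ and $\widehat T=\sum_{i<j}T_{ij}$, as quadratic forms on symmetric functions. Thus $H=\widehat P$.

\begin{example}
For two particles take the variables $Z=(z_1+z_2)/\sqrt2$ and $u=(z_1-z_2)/\sqrt2$. Then $Q_{12}=2u\partial_u$ and
\begin{equation}\label{chi}
P=\sum_{p\geq0}\proj{\chi_{p,0}},\qquad \chi_{m,s}=\frac{Z^mu^s}{\sqrt{m!\,s!}} .
\end{equation}
In other words, $P$ sets $u$ equal to $0$. A symmetric function is even in $u$. Hence $\ker H_N$ consists of the elements of $\mathcal H_N$ that are divisible by the Laughlin function $\prod_{i<j}(z_i-z_j)^2$. On this kernel $L_N\geq N(N-1)$, with equality only for scalar multiples of the Laughlin function.
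\end{example}

We shall also need the coherent states $\kappa_w(z)=e^{wz-|w|^2/2}$, $w\in\mathbb C$. They satisfy $|\langle\kappa_w,\kappa_{w'}\rangle|=e^{-|w-w'|^2/2}$. Let $\av_{|w|^2=r}$ denote the average over a circle, and let $\pi_r(\ell)=e^{-r}r^\ell/\ell!$ be the Poisson weights. Expansion in monomials gives, for $b\geq0$,
\begin{equation}\label{coherent}
\av_{|w|^2=r}\proj{\kappa_w}=\pi_r(z\partial),\qquad
\frac1\pi\int e^{-b|w|^2}\proj{\kappa_w}\,d^2w=(1+b)^{-z\partial-1}.
\end{equation}
Since $\kappa_w\otimes\kappa_w=\kappa_{\sqrt2w}(Z)$, we have
\begin{equation}\label{resolution}
G_w:=\proj{\kappa_w\otimes\kappa_w}\leq P,\qquad \frac2\pi\int G_w\,d^2w=P .
\end{equation}

\section{Recoupling coefficients and the square of the Hamiltonian}\label{recoupling}

\subsection{Three bosons and the Krawtchouk polynomials}
The transposition $(23)$ exchanges the following two coupling trees:
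\begin{center}
\begin{tikzpicture}[scale=0.8]
\foreach \a/\b/\c in {0/2/3,5/3/2}{
\begin{scope}[xshift=\a cm]
\draw (0,0)--(1.2,1.4)--(2.4,0);
\draw (0.6,0.7)--(1.2,0);
\fill (0,0) circle (2pt) node[below]{$1$};
\fill (1.2,0) circle (2pt) node[below]{$\b$};
\fill (2.4,0) circle (2pt) node[below]{$\c$};
\fill (0.6,0.7) circle (2pt) node[left]{$Q_{1\b}$};
\fill (1.2,1.4) circle (2pt) node[above]{$Q_{123}$};
\end{scope}}
\draw (3.5,0.7) node{$\longleftrightarrow$};
\end{tikzpicture}
\end{center}
The variables adapted to the first tree are the centre of mass $(z_1+z_2+z_3)/\sqrt3$ and
\[
u=\frac{z_1-z_2}{\sqrt2},\qquad v=\frac{z_1+z_2-2z_3}{\sqrt6}.
\]
One has $Q_{12}/2=u\partial_u$ and $Q_{123}/3=u\partial_u+v\partial_v$. Up to a function of the centre of mass, the joint eigenvectors of these operators are $\psi_{s,\ell}=u^sv^\ell/\sqrt{s!\,\ell!}$. We need only the diagonal recoupling coefficients. They are a special case of those in \cite{CVV,VdJ}, and we compute them to fix the signs.

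\begin{lemma}\label{sixj}
The numbers $R_s(\ell)=\langle\psi_{s,\ell},(23)\psi_{s,\ell}\rangle$ are given by
\begin{equation}\label{R}
R_s(\ell)=\frac{(-1)^\ell}{2^{s+\ell}}\sum_{k\geq0}\binom sk\binom\ell k(-3)^k .
\end{equation}
Moreover $\langle\psi_{s,\ell},(23)\psi_{s,\ell'}\rangle=0$ if $\ell\neq\ell'$.
\end{lemma}

\begin{proof}
The transposition acts by the reflection
\[
u\mapsto\tfrac12(u+\sqrt3\,v),\qquad v\mapsto\tfrac12(\sqrt3\,u-v).
\]
It preserves the degree, which gives the second statement. The number $R_s(\ell)$ is the coefficient of $u^sv^\ell$ in $2^{-s-\ell}(u+\sqrt3v)^s(\sqrt3u-v)^\ell$.
\end{proof}

The sum in \eqref{R} equals $\binom{s+\ell}{s}K_s(\ell;\frac14,s+\ell)$ in the usual notation for Krawtchouk polynomials.

\begin{example}\label{three}
On symmetric functions of degree $\ell$ in $u$ and $v$, the operator $H_3$ has rank at most one and trace $1+2R_0(\ell)=1+2(-1/2)^\ell$. This number vanishes for $\ell=1$. The gap of $H_3$ is $3/4$, and it is attained at $\ell=3$.
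\end{example}

\subsection{The case of $N$ bosons}
Let $N\geq2$ and fix $\Psi\in\mathcal H_N$.

\begin{definition}
Put $F=\binom N2^{1/2}P_{12}\Psi$. For $j\geq3$ let $\Pi_j^\ell$ be the spectral projector of $Q_{12j}/3-Q_{12}/2$ for the eigenvalue $\ell$. We set
\[
E=\|F\|^2=\langle\Psi,H\Psi\rangle,\qquad
\nu_\ell=\sum_{j\geq3}\|\Pi_j^\ell F\|^2,\qquad
D=\sum_{3\leq j<k}\langle F,P_{jk}F\rangle .
\]
\end{definition}

When $E>0$, the ratio $\nu_\ell/E$ is the mean number of bosons with angular momentum $\ell$ relative to a colliding pair. As $\sum_\ell\nu_\ell=(N-2)E$ and $|R_s(\ell)|\leq1$, all series below converge absolutely.

\begin{proposition}\label{square}
We have $\nu_1=0$ and
\begin{equation}\label{Hsquare}
\|H\Psi\|^2=E+2\sum_\ell R_0(\ell)\nu_\ell+D .
\end{equation}
Furthermore, for every $s\geq0$,
\begin{equation}\label{positivity}
E+\sum_\ell R_s(\ell)\nu_\ell\geq0 .
\end{equation}
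\end{proposition}

\begin{proof}
The vector $\Pi_3^1F$ depends only on the component of $\Psi$ of degree one in $u$ and $v$. That component is invariant under the permutations of $\{1,2,3\}$. These have no nonzero invariant vector in the span of $u$ and $v$, so the component vanishes. The same holds with any $j\geq3$ in place of $3$, and $\nu_1=0$.

The function $F$ does not depend on $u$. Hence $F_s=u^sF/\sqrt{s!}$ has the same norm as $F$. Expand $F=\sum_\ell\psi_{0,\ell}\,g_\ell$, where $g_\ell$ is a function of $z_1+z_2+z_3$ and $z_4,\dots,z_N$. Then $F_s=\sum_\ell\psi_{s,\ell}\,g_\ell$. Lemma \ref{sixj} and the symmetry of $F_s$ in $z_3,\dots,z_N$ give
\begin{equation}\label{exchange}
\sum_{j\geq3}\langle F_s,(2j)F_s\rangle=\sum_\ell R_s(\ell)\nu_\ell .
\end{equation}
On functions symmetric in $z_3,\dots,z_N$, the operator $1+\sum_{j\geq3}(2j)$ acts as $N-1$ times the orthogonal projector onto functions symmetric in $z_2,\dots,z_N$. Its expectation in $F_s$ is therefore nonnegative. This is \eqref{positivity}.

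Finally, $\|H\Psi\|^2=\binom N2\langle P_{12}\Psi,H\Psi\rangle$ by symmetry. The term $P_{12}$ of $H$ contributes $E$. The terms $P_{jk}$ with $j,k\geq3$ commute with $P_{12}$ and contribute $D$. The terms $P_{1j}$ and $P_{2j}$ contribute equally, and $P_{1j}\Psi=(2j)P_{12}\Psi$. Formula \eqref{exchange} with $s=0$ completes the proof.
\end{proof}

By \eqref{Hsquare}, we have to bound from below the expression
\[
E+2\nu_0+\tfrac12\nu_2-\tfrac14\nu_3+\tfrac18\nu_4-\tfrac1{16}\nu_5+\dots+D .
\]
The inequalities \eqref{positivity} will account for most of the negative terms. The remainder is handled by the fact that a high density near the pair makes $D$ large.

\section{The spectral gap}\label{gap}

\subsection{Occupation of one and of two coherent states}
Let $n_w=\widehat V$ with $V=\proj{\kappa_w}$ be the number of bosons in the state $\kappa_w$. Its spectrum consists of integers and $\widehat G_w=n_w(n_w-1)/2$. Hence $(n_w-1)(n_w-2)\geq0$ reads
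\begin{equation}\label{one}
n_w\leq1+\widehat G_w .
\end{equation}
Two overlapping coherent states obey a better bound. Let $G_{w,w'}\leq P$ be the orthogonal projector onto the span of $\kappa_w\otimes\kappa_w$ and $\kappa_{w'}\otimes\kappa_{w'}$.

\begin{lemma}\label{two}
If $|w-w'|^2=2\log2$, then $n_w+n_{w'}\leq\frac32+6\,\widehat G_{w,w'}$.
\end{lemma}

\begin{proof}
The overlap of the two states has modulus $1/2$. Up to phases they are therefore equal to $(\sqrt3e_+\pm e_-)/2$, with $e_+$ and $e_-$ orthonormal. The range of $G_{w,w'}$ has the orthonormal basis
\[
\frac{e_+\otimes e_-+e_-\otimes e_+}{\sqrt2},\qquad\frac{3e_+\otimes e_++e_-\otimes e_-}{\sqrt{10}} .
\]
Let $b_\pm$ be the annihilation operators of $e_\pm$ and $n_\pm=b_\pm^*b_\pm$. Then
\begin{align*}
M&:=n_w+n_{w'}=\tfrac32n_++\tfrac12n_-,\\
J&:=\widehat G_{w,w'}=n_+n_-+\tfrac1{20}(3b_+^2+b_-^2)^*(3b_+^2+b_-^2).
\end{align*}
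Both operators act on these two modes only and preserve $m=n_++n_-$. We work at fixed $m$ in the basis $|n_+,n_-\rangle$.

For $m\leq1$ we have $M\leq3/2$. On $|1,1\rangle$ we have $M=2$ and $J=1$. The other states with $m\leq3$ form three blocks:
\[
\begin{array}{lll}
|2,0\rangle,\ |0,2\rangle: & M=\operatorname{diag}(3,1), & J=\frac1{10}\begin{pmatrix}9&3\\3&1\end{pmatrix},\\[10pt]
|3,0\rangle,\ |1,2\rangle: & M=\operatorname{diag}(\frac92,\frac52), & J=\frac1{10}\begin{pmatrix}27&3\sqrt3\\3\sqrt3&21\end{pmatrix},\\[10pt]
|2,1\rangle,\ |0,3\rangle: & M=\operatorname{diag}(\frac72,\frac32), & J=\frac1{10}\begin{pmatrix}29&3\sqrt3\\3\sqrt3&3\end{pmatrix}.
\end{array}
\]
The three matrices $\frac32+6J-M$ have positive diagonal entries and determinants $1.05$, $143.4$ and $18$. This settles $m\leq3$.

In the last two blocks, $8J-M$ has positive diagonal entries and determinants $227.25$ and $0.45$. So $M\leq8J$ for three bosons. For $m\geq4$ we sum this inequality over all triples of bosons and obtain $\binom{m-1}2M\leq8(m-2)J$. Hence $M\leq16J/(m-1)\leq6J$.
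\end{proof}

\subsection{The density around a pair}
For $x\in\mathbb C$ let $\Phi_x\in\mathcal H_{N-2}$ be $\sqrt{2/\pi}$ times the partial inner product of $\kappa_x\otimes\kappa_x$ with $F$ in the first two variables. It describes the other bosons when the pair is found at $x$. By \eqref{resolution},
\begin{equation}\label{ED}
E=\int\|\Phi_x\|^2\,d^2x,\qquad D=\int\langle\Phi_x,H\Phi_x\rangle\,d^2x .
\end{equation}
We introduce the two-body operators
\[
S_r(x)=\av_{|h|^2=3r/2}G_{x+h},\qquad T_r(x)=\av_{|h|^2=3r/2}G_{x+h,x+h'} .
\]
In the second one $r\geq1$, and $h'$ is obtained by rotating $h$ through a fixed angle, chosen so that $|h-h'|^2=2\log2$. Both operators lie between $0$ and $P$.

\begin{proposition}\label{density}
For $r>0$ and for $r\geq1$ respectively,
\begin{align}
\sum_\ell\pi_r(\ell)\nu_\ell&\leq\frac32E+\frac32\int\langle\Phi_x,\widehat S_r(x)\Phi_x\rangle\,d^2x,\label{densityone}\\
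\sum_\ell\pi_r(\ell)\nu_\ell&\leq\frac98E+\frac92\int\langle\Phi_x,\widehat T_r(x)\Phi_x\rangle\,d^2x.\label{densitytwo}
\end{align}
\end{proposition}

\begin{proof}
In the variables of the first coupling tree, $\kappa_x\otimes\kappa_x\otimes\kappa_{x+h}$ is again a product of coherent states. Its parameters are $\sqrt3(x+h/3)$ for the centre of mass, $0$ for $u$, and $-\sqrt{2/3}\,h$ for $v$. Formula \eqref{coherent} gives
\[
\av_{|h|^2=3r/2}\,\frac2\pi\int\proj{\kappa_x\otimes\kappa_x\otimes\kappa_{x+h}}\,d^2x=\frac23\sum_\ell\pi_r(\ell)\,P_{12}\Pi_3^\ell .
\]
Taking the expectation in $F$ and multiplying by $N-2$, we find
\[
\sum_\ell\pi_r(\ell)\nu_\ell=\frac32\int\av_{|h|^2=3r/2}\langle\Phi_x,n_{x+h}\Phi_x\rangle\,d^2x .
\]
Now \eqref{one} yields \eqref{densityone}. The average is unchanged if $n_{x+h}$ is replaced by $(n_{x+h}+n_{x+h'})/2$, and then Lemma \ref{two} yields \eqref{densitytwo}.
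\end{proof}

\subsection{Combination of the inequalities}
The next lemma is verified in Appendix \ref{calculation}.

\begin{lemma}\label{certificate}
Let
\[
\varepsilon_\ell=\frac{124R_2(\ell)+88R_3(\ell)+40R_4(\ell)+8R_5(\ell)}{375}-2R_0(\ell).
\]
For every integer $\ell\geq0$ other than $1$,
\begin{equation}\label{cover}
\varepsilon_\ell\leq\frac16\,\pi_4(\ell)+\frac3{80}\,\pi_{12}(\ell)+\frac1{3200}\Big(\frac{19}{20}\Big)^\ell .
\end{equation}
\end{lemma}

The last term equals $\frac1{160}\int\pi_r(\ell)\,d\sigma(r)$, where $d\sigma(r)=\frac1{19}e^{-r/19}dr$ is a probability measure on $(0,\infty)$. Accordingly we put
\[
W_x=\frac92\Big(\frac16T_4(x)+\frac3{80}T_{12}(x)\Big)+\frac3{320}\int S_r(x)\,d\sigma(r).
\]
The sum of the coefficients shows that
\begin{equation}\label{W}
0\leq W_x\leq\frac{297}{320}\,P .
\end{equation}

\begin{proposition}\label{local}
For every $N\geq2$ and every $\Psi\in\mathcal H_N$,
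\[
\|H\Psi\|^2\geq\int\Big\langle\Phi_x,\Big(\frac1{15}+H-\widehat W_x\Big)\Phi_x\Big\rangle\,d^2x .
\]
\end{proposition}

\begin{proof}
The coefficients of $R_2,\dots,R_5$ in $\varepsilon_\ell$ are positive with sum $52/75$. So \eqref{positivity} gives
\[
2\sum_\ell R_0(\ell)\nu_\ell\geq-\frac{52}{75}E-\sum_\ell\varepsilon_\ell\nu_\ell .
\]
Since $\nu_\ell\geq0$ and $\nu_1=0$, we may insert \eqref{cover}. We apply \eqref{densitytwo} to its first two terms and \eqref{densityone} to the third. As $\frac98(\frac16+\frac3{80})+\frac3{320}=\frac{153}{640}$, we get
\[
\sum_\ell\varepsilon_\ell\nu_\ell\leq\frac{153}{640}E+\int\langle\Phi_x,\widehat W_x\Phi_x\rangle\,d^2x .
\]
The claim follows from \eqref{Hsquare} and \eqref{ED}, because
\[
1-\frac{52}{75}-\frac{153}{640}=\frac{649}{9600}>\frac1{15}.\qedhere
\]
\end{proof}

This brings us to the main result.

\begin{theorem}\label{main}
For every $N\geq2$ one has $H_N^2\geq\frac1{15}H_N$. Consequently $H_N$ has no spectrum in the interval $(0,1/15)$.
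\end{theorem}

\begin{proof}
By \eqref{W} we have $\widehat W_x\leq H$. Proposition \ref{local} and \eqref{ED} then give $\|H\Psi\|^2\geq\frac1{15}\langle\Psi,H\Psi\rangle$ for all $\Psi\in\mathcal H_N$. The operator $H_N$ is bounded and self-adjoint, so the spectral theorem applies.
\end{proof}

\section{The yrast line and incompressibility}\label{yrast}

Theorem \ref{main} says that any compression of the Laughlin state costs at least a fixed energy. We now show that the cost grows with the amount of compression. For this we use the term $H-\widehat W_x$ that was discarded above, and the fact that $W_x$ is concentrated near $x$.

\subsection{The local energy}
For $\lambda>0$ define
\[
U_\lambda(x)=\frac2\pi\int e^{-2\lambda|w-x|^2}\,\widehat G_w\,d^2w .
\]
This operator decreases with $\lambda$ and lies between $0$ and $H$. By \eqref{coherent},
\begin{equation}\label{U}
U_\lambda(0)=\widehat Y,\qquad Y=\sum_p(1+\lambda)^{-p-1}\proj{\chi_{p,0}} .
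\end{equation}
The unitary operator $e^{xz-\bar x\partial}$ maps $\kappa_w$ to $\kappa_{w+x}$ up to a phase. Applied to all particles it commutes with $H$, and it carries $W_0$ to $W_x$ and $U_\lambda(0)$ to $U_\lambda(x)$. We refer to it as the translation by $x$.

\begin{lemma}\label{WU}
If $\lambda$ is small enough, then $\widehat W_x\leq\frac{19}{20}U_\lambda(x)$ for all $x$.
\end{lemma}

\begin{proof}
We may take $x=0$. The operator $W_0$ commutes with rotations and satisfies \eqref{W}. Hence $W_0=\sum_p\tau_p\proj{\chi_{p,0}}$ with $0\leq\tau_p\leq\frac{297}{320}<\frac{19}{20}$. It is enough to show that $\tau_p$ decays exponentially. The two vectors that define $G_{h,h'}$ have overlap of modulus $1/4$, so $G_{h,h'}\leq\frac43(G_h+G_{h'})$ and $T_r(0)\leq\frac83S_r(0)$. The eigenvalue of $S_r(0)$ on $\chi_{p,0}$ is $\pi_{3r}(p)$, and $\int\pi_{3r}(p)\,d\sigma(r)=\frac1{58}(\frac{57}{58})^p$. This gives the required decay.
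\end{proof}

Fix $N$ and $0<\omega\leq\mu$. Let $\mathcal N$ be the particle number on $\bigoplus_{n\leq N}\mathcal H_n$, and let $g$ be the lowest eigenvalue of $H+\omega L-\mu\mathcal N$ on that space. It exists because $H\geq0$ and the eigenspaces of $L$ are finite-dimensional. We put
\[
X=H+\omega L-\mu\mathcal N-g\geq0 .
\]

\begin{lemma}\label{UX}
There is a universal $\lambda_0>0$ such that, if $0<\lambda\leq\lambda_0$ and $\mu=\lambda^2$, then $\frac{19}{20}U_\lambda(x)\leq X+\frac1{30}$ for all $x$.
\end{lemma}

\begin{proof}
The letter $C$ stands for universal constants. At first we let $0<\lambda\leq1/6$ be unrelated to $\mu$, and we set
\[
t=\frac1{1+\lambda},\qquad q=2t-1,\qquad \mathsf k=(z-\bar x)(\partial-x),\qquad B=1-q^{\mathsf k}.
\]
The one-body operator $\mathsf k$ is the translate of $z\partial$, so $0\leq B\leq1$.

Apply the isometry $f\mapsto Bf\oplus\sqrt{1-B^2}f$ to every particle of a state, and trace out the Fock space of the second summand; see \cite{Lewin}. The result is a mixed state with at most $N$ particles. Its one-body and two-body density matrices are those of the original state, multiplied on both sides by $B$ and $B\otimes B$. Since $X\geq0$ in this new state,
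\begin{equation}\label{variational}
\widehat{P'}+\omega\,\widehat{Bz\partial B}-\mu\,\widehat{B^2}\geq g,\qquad P'=(B\otimes B)P(B\otimes B).
\end{equation}

\emph{Step 1: the two-body term.} By translation we may take $x=0$ in this step. Multiplying $z_1$ or $z_2$ by $q$ turns $Z$ into $t(Z\mp\lambda u)$. In the basis \eqref{chi} we thus have $(B\otimes B)\chi_{p,0}=\alpha_p\chi_{p,0}+\rho_p$, with
\[
\alpha_p=1-2t^p+q^p,\qquad \rho_p=-2t^p\sum_{s=2,4,\dots}\binom ps^{1/2}\lambda^s\chi_{p-s,s}.
\]
Here $0\leq\alpha_p\leq1-t^p$, because $B\geq0$ and $0\leq q\leq t$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{Pprime}
P'\leq\sum_p(1-t^p)\proj{\chi_{p,0}}+\Theta,\qquad\Theta=\sum_pt^{-p}\proj{\rho_p}.
\end{equation}
We apply it once more with the weights $2^{-s/2}$, $s=2,4,\dots$, whose sum is $1$:
\[
\Theta\leq4\sum_{m\geq0}\ \sum_{s=2,4,\dots}2^{s/2}\,t^{m+s}\binom{m+s}s\lambda^{2s}\,\proj{\chi_{m,s}} .
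\]
Now $\binom{m+s}s(\lambda/2)^s\leq(1+\lambda/2)^{m+s}$ and $t(1+\lambda/2)\leq(1+\lambda/3)^{-1}$. Also $(2\sqrt2\lambda)^s\leq32\lambda^22^{-s}$ for $s\geq2$. Together with \eqref{coherent} this gives
\begin{align*}
\Theta&\leq128\lambda^2\sum_{m,s\geq0}(1+\lambda/3)^{-m}2^{-s}\proj{\chi_{m,s}}\\
&\leq C\lambda^2\iint e^{-\lambda|\zeta|^2/3-|\eta|^2}\proj{\kappa_w\otimes\kappa_{w'}}\,d^2\zeta\,d^2\eta,
\end{align*}
where $w=(\zeta+\eta)/\sqrt2$ and $w'=(\zeta-\eta)/\sqrt2$.

Let $b$ and $b'$ be the annihilation operators of $\kappa_w$ and $\kappa_{w'}$. Summed over pairs of particles, the last projector becomes $\frac12b^*b'^*bb'$. We have $b^*b'^*bb'=n_wn_{w'}-\langle\kappa_w,\kappa_{w'}\rangle b^*b'$. By the Cauchy--Schwarz inequality and \eqref{one},
\[
b^*b'^*bb'\leq\tfrac12\big(n_w^2+n_w+n_{w'}^2+n_{w'}\big)\leq2\big(1+\widehat G_w+\widehat G_{w'}\big).
\]
Moreover $\lambda|\zeta|^2/3+|\eta|^2\geq\lambda|w|^2/3+|\eta|^2/2$, and likewise for $w'$. Integration over $\eta$ at fixed $w$ or $w'$ gives $\widehat\Theta\leq C\lambda+C\lambda^2U_{\lambda/6}(0)$. In view of \eqref{U} and \eqref{Pprime} we conclude that
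\begin{equation}\label{stepone}
\widehat{P'}\leq H-U_\lambda(x)+C\lambda+C\lambda^2U_{\lambda/6}(x).
\end{equation}

\emph{Step 2: the one-body terms.} Clearly $1-B^2\leq2t^{\mathsf k}$. Next,
\[
\partial B=B\partial+q^{\mathsf k/2}\cdot(1-q)q^{\mathsf k/2}(\partial-x).
\]
The row $(B,q^{\mathsf k/2})$ is a contraction because $B^2+q^{\mathsf k}\leq1$. Hence
\[
Bz\partial B\leq z\partial+(1-q)^2\,\mathsf k\,q^{\mathsf k-1}\leq z\partial+t^{\mathsf k}.
\]
The last step uses $t^k\geq kq^{k-1}(1-q)/2$, from the binomial theorem, and $1-q\leq1/2$. Finally \eqref{coherent} and \eqref{one} give
\[
\widehat{t^{\mathsf k}}=\frac{1+\lambda}\pi\int e^{-\lambda|w-x|^2}n_w\,d^2w\leq C\lambda^{-1}+CU_{\lambda/6}(x).
\]

\emph{Step 3: iteration.} We insert these bounds and \eqref{stepone} in \eqref{variational}, and use $\omega\leq\mu$. For every $0<\lambda\leq1/6$ we obtain
\[
U_\lambda(x)\leq X+C(\lambda+\mu/\lambda)+C(\lambda^2+\mu)\,U_{\lambda/6}(x).
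\]
Fix this constant $C$ and take $\mu=\lambda^2$. Let $u_j$ be the expectation of $U_{\lambda/6^j}(x)$ in a unit vector of the form domain of $L$. The last inequality, used with $\lambda/6^j$ in place of $\lambda$, gives
\[
u_j\leq\langle X\rangle+2C\,6^j\lambda+2C\lambda^2u_{j+1}.
\]
The sequence $u_j$ is bounded by $\langle H\rangle$. If $2C\lambda^2\leq1/20$, iteration yields $u_0\leq\frac{20}{19}\langle X\rangle+3C\lambda$. This proves the lemma as soon as $3C\lambda\leq1/30$ as well.
\end{proof}

\subsection{A linear bound on the yrast line}

\begin{theorem}\label{linear}
There is a constant $c>0$ such that, for every $N\geq2$,
\[
H_N\geq\frac cN\big(N(N-1)-L_N\big).
\]
\end{theorem}

\begin{proof}
Fix $\lambda$ so small that Lemmas \ref{WU} and \ref{UX} apply and $\mu=\lambda^2<1/60$. Put $c=\mu/2$ and $\omega=c/N$. The two lemmas give $\widehat W_x\leq X+\frac1{30}$, that is,
\begin{equation}\label{HW}
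H-\widehat W_x\geq g-\omega L+\mu\mathcal N-\tfrac1{30}.
\end{equation}

Choose a unit vector $\Psi$ with $X\Psi=0$ which is a joint eigenvector of $H$, $L$ and $\mathcal N$. Call the eigenvalues $E$, $l$ and $n$, so that $g=E+\omega l-\mu n$. Suppose that $E>0$. Then $n\geq2$, and the vectors $\Phi_x$ attached to $\Psi$ are polynomials of degree at most $l$ in $n-2$ variables. Proposition \ref{local} and \eqref{HW} give
\[
E^2\geq E\Big(\frac1{30}+g-\omega l+\mu(n-2)\Big)=E\Big(E+\frac1{30}-2\mu\Big)>E^2,
\]
which is absurd. So $E=0$, and therefore $l\geq n(n-1)$.

The sequence $\omega n(n-1)-\mu n$ decreases for $0\leq n\leq N$, because $2\omega N=\mu$. It follows that $g\geq\omega N(N-1)-\mu N$. The inequality $X\geq0$ on $\mathcal H_N$ now gives the result.
\end{proof}

At filling factor $\nu$, that is for $L\sim N^2/(2\nu)$, the energy per particle is thus asymptotically at least $c\,(1-1/(2\nu))$. Its minimum vanishes for $\nu<1/2$. This kink at $\nu=1/2$ expresses the incompressibility of the Laughlin liquid.

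In a rotating harmonic trap the Hamiltonian is $H_N+\omega L_N$ \cite{LS}. The gap alone shows that its ground state is the Laughlin function when $15\,\omega N(N-1)<1$. Theorem \ref{linear} gives the correct order of the threshold.

\begin{corollary}
Let $N\geq2$. For $0<\omega<c/N$ the Laughlin function is the unique ground state of $H_N+\omega L_N$. For $\omega\geq4/N$ it is not a ground state.
\end{corollary}

\begin{proof}
The Laughlin function has energy $\omega N(N-1)$. Let $0<\omega<c/N$. States with $L<N(N-1)$ have a larger energy by Theorem \ref{linear}, and states with $L>N(N-1)$ have a larger energy because $H\geq0$. At $L=N(N-1)$ the kernel of $H$ is one-dimensional.

For the second statement, put one boson in each of the states $1,z,\dots,z^{N-1}$. Then $L=N(N-1)/2$ and
\[
\langle H\rangle=\sum_{0\leq j<k<N}2^{1-j-k}\binom{j+k}j\leq2N-3,
\]
since each value of $j+k$ contributes at most $1$. The energy of this state is smaller than $\omega N(N-1)$ if $\omega\geq4/N$.
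\end{proof}

\section{Conclusion}

We have written the square of the contact Hamiltonian in terms of the $6j$-symbols of the oscillator algebra and used the same symbols to constrain the distribution of bosons around a colliding pair. This has given a gap of at least $1/15$ above the zero modes, uniformly in the particle number and the angular momentum, and a linear lower bound on the yrast line. We have not tried to optimize the constants; by Example \ref{three}, the best uniform gap is at most $3/4$. The results concern bosons in the plane at filling factor $1/2$. The other Laughlin states, the sphere and the torus are not treated here.

\appendix

\section{Verification of Lemma \ref{certificate}}\label{calculation}

By \eqref{R} we have
\[
\varepsilon_\ell=\frac{(-1)^\ell f(\ell)}{1500\cdot2^\ell},
\]
where
\begin{align*}
f(\ell)&=-3000+\sum_k\left[124\binom2k+44\binom3k+10\binom4k+\binom5k\right](-3)^k\binom\ell k\\
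&=-2821-1275\,\ell+2934\binom\ell2-2538\binom\ell3+1215\binom\ell4-243\binom\ell5 .
\end{align*}
The first values of this polynomial are the following.
\[
\begin{array}{rr|rr|rr|rr}
\ell&f(\ell)&\ell&f(\ell)&\ell&f(\ell)&\ell&f(\ell)\\\hline
0&-2821&6&-454&12&26132&18&-12001\\
1&-4096&7&-1540&13&39572&19&-100918\\
2&-2437&8&-1555&14&52220&20&-244978\\
3&-382&9&608&15&60080&21&-462028\\
4&746&10&5813&16&57455&22&-773074\\
5&596&11&14438&17&36704&23&-1202524
\end{array}
\]
Apart from $\ell=1$, there are nine indices $\ell\leq22$ with $\varepsilon_\ell>0$. For each of them a single term on the right of \eqref{cover} suffices. In the next table the first row of values is rounded up and the other two are rounded down.
\[
\begin{array}{l|rrrrrrrrr}
\ell&3&4&7&10&12&14&16&19&21\\\hline
10^5\,\varepsilon_\ell&3184&3109&803&379&426&213&59&13&15\\
10^5\,\pi_4(\ell)/6&3256&3256&992&&&&&&\\
10^5\cdot3\pi_{12}(\ell)/80&&&&393&428&339&203&60&20
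\end{array}
\]
For the remaining indices we expand $f$ at $23$:
\begin{align*}
-f(23+k)={}&1202524+575907\,k+178398\binom k2\\
&+36072\binom k3+4374\binom k4+243\binom k5 .
\end{align*}
Each coefficient is less than half of the preceding one. Hence, for all integers $k\geq0$,
\[
|f(23+k)|\leq1202524\,(3/2)^k .
\]
Since $\frac{15}{32}(1.9)^{23}>1208000$, we have $|f(\ell)|\leq\frac{15}{32}(1.9)^\ell$ for all $\ell\geq23$. This is the inequality $|\varepsilon_\ell|\leq\frac1{3200}(19/20)^\ell$, and Lemma \ref{certificate} is proved.

\begin{thebibliography}{99}

\bibitem{BP} G.~F. Bertsch and T. Papenbrock, \emph{Yrast line for weakly interacting trapped bosons}, Phys. Rev. Lett. \textbf{83} (1999), 5412.

\bibitem{Cooper} N.~R. Cooper, \emph{Rapidly rotating atomic gases}, Adv. Phys. \textbf{57} (2008), 539--616.

\bibitem{CVV} N. Cramp\'e, W. van de Vijver and L. Vinet, \emph{Racah problems for the oscillator algebra, the Lie algebra $\mathfrak{sl}_n$, and multivariate Krawtchouk polynomials}, arXiv preprint (2019).

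\bibitem{Delsarte} P. Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. \textbf{10} (1973).

\bibitem{GLLWK} Q. Gao, R.~A. Lanzetta, P. Ledwith, J. Wang and E. Khalaf, \emph{Bootstrapping the quantum Hall problem}, arXiv:2409.10619.

\bibitem{GP} C. Garrod and J.~K. Percus, \emph{Reduction of the $N$-particle variational problem}, J. Math. Phys. \textbf{5} (1964), 1756--1776.

\bibitem{Haldane} F.~D.~M. Haldane, \emph{Fractional quantization of the Hall effect: a hierarchy of incompressible quantum fluid states}, Phys. Rev. Lett. \textbf{51} (1983), 605--608.

\bibitem{HV} M.~S. Hussein and O.~K. Vorov, \emph{Generalized yrast states of a Bose--Einstein condensate in a harmonic trap for a universality class of interactions}, Phys. Rev. A \textbf{65} (2002), 035603.

\bibitem{Knabe} S. Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets}, J. Stat. Phys. \textbf{52} (1988), 627--638.

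\bibitem{Laughlin} R.~B. Laughlin, \emph{Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations}, Phys. Rev. Lett. \textbf{50} (1983), 1395--1398.

\bibitem{LNWY} M. Lemm, B. Nachtergaele, S. Warzel and A. Young, \emph{The charge gap is greater than the neutral gap in fractional quantum Hall systems}, arXiv:2410.11645.

\bibitem{Lewin} M. Lewin, \emph{Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal. \textbf{260} (2011), 3535--3595.

\bibitem{LS} M. Lewin and R. Seiringer, \emph{Strongly correlated phases in rapidly rotating Bose gases}, J. Stat. Phys. \textbf{137} (2009), 1040--1062.

\bibitem{LRY} E.~H. Lieb, N. Rougerie and J. Yngvason, \emph{Local incompressibility estimates for the Laughlin phase}, Comm. Math. Phys. \textbf{365} (2019), 431--470.

\bibitem{NWY} B. Nachtergaele, S. Warzel and A. Young, \emph{Spectral gaps and incompressibility in a $\nu=1/3$ fractional quantum Hall system}, Comm. Math. Phys. \textbf{383} (2021), 1093--1149.

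\bibitem{RJ} N. Regnault and Th. Jolicoeur, \emph{Quantum Hall fractions in rotating Bose--Einstein condensates}, Phys. Rev. Lett. \textbf{91} (2003), 030402.

\bibitem{Rougerie} N. Rougerie, \emph{On the Laughlin function and its perturbations}, S\'eminaire Laurent Schwartz, EDP et applications (2018--2019).

\bibitem{RSY} N. Rougerie, S. Serfaty and J. Yngvason, \emph{Quantum Hall phases and plasma analogy in rotating trapped Bose gases}, J. Stat. Phys. \textbf{154} (2014), 2--50.

\bibitem{SY} R. Seiringer and J. Yngvason, \emph{Emergence of Haldane pseudo-potentials in systems with short-range interactions}, J. Stat. Phys. \textbf{181} (2020), 448--464.

\bibitem{TK} S.~A. Trugman and S. Kivelson, \emph{Exact results for the fractional quantum Hall effect with general interactions}, Phys. Rev. B \textbf{31} (1985), 5280--5284.

\bibitem{VdJ} J. Van der Jeugt, \emph{Coupling coefficients for Lie algebra representations and addition formulas for special functions}, J. Math. Phys. \textbf{38} (1997), 2728--2740.

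\bibitem{WY} S. Warzel and A. Young, \emph{A bulk spectral gap in the presence of edge states for a truncated pseudopotential}, Ann. Henri Poincar\'e \textbf{24} (2023), 133--178.

\bibitem{WGS} N.~K. Wilkin, J.~M.~F. Gunn and R.~A. Smith, \emph{Do attractive bosons condense?}, Phys. Rev. Lett. \textbf{80} (1998), 2265--2268.

\end{thebibliography}

\end{document}
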